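# Beyond Pólya–Vinogradov for almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost all primes $p$, every incomplete Kloosterman sum modulo $p$ of length at least $p^{7/16+\varepsilon}$ has power-saving cancellation, uniformly in its coefficients and in the position of the interval. This passes the Pólya–Vinogradov barrier $p^{1/2}$. We also prove that almost all Dirichlet characters of prime modulus cancel in *every* interval of length $H$ once $H/\log p\to\infty$, which is the optimal range. For these characters the largest mixed character sum has order $\sqrt p\log\log p$, the order conjectured by Montgomery for the Legendre symbol. The proofs use the recently established uniform zero-free half-plane for Dedekind zeta functions.

## 1. Introduction

Write $e(t)=e^{2\pi it}$, and let $\bar n$ be the inverse of $n$ modulo $p$. An interval is a finite set of consecutive integers. The notation $p\sim P$ means that $p$ is a prime in $(P,2P]$.

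The Pólya–Vinogradov inequality bounds the partial sums of a nonprincipal character modulo $p$ by $O(\sqrt p\log p)$. Montgomery and Vaughan [MV] improved this to $O(\sqrt p\log\log p)$ on GRH. Granville and Soundararajan [GS] described the characters with large sums, and improved both bounds for characters of odd order.

These arguments rely on the multiplicativity of the Fourier coefficients $\bar\chi(n)$. An additive twist replaces those coefficients by $\bar\chi(x+n)$, with $x$ arbitrary, and multiplicativity is lost. It is also absent for Kloosterman sums. This paper gives a method for these two situations.

### The analytic input

**Theorem A** ([CT], [Li]). *There is $\Theta<1$ such that, for every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zeros with $\operatorname{Re}s>\Theta$.*

Extending OpenAI's quasi-Riemann hypothesis [OA], Cureton and Thorner [CT, Theorem 1.1] obtain $\Theta=31/32$. Liu [Li, Main theorem] obtains a value slightly below $7/8$. These are recent preprints, and Theorem A is the only statement from them that we use.

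Throughout, fix an admissible $\Theta\in[1/2,1)$ and put $\delta=1-\Theta$. All constants may depend on $\Theta$. To my knowledge, the results below were not known even on GRH, which gives $\Theta=1/2$.

### Kloosterman sums

Hooley [Ho] conjectured strong cancellation in short sums $\sum_{n\in I}e(c\bar n/p)$. The main known results are as follows.

- Completion and Weil's bound give $O(\sqrt p\log p)$. Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan [F+] obtained cancellation whenever $|I|/\sqrt p\to\infty$.
- For initial intervals $[1,p^\varepsilon]$, Bourgain and Garaev [BG], following Karatsuba, save a power of $\log p$.
- Power savings in short intervals are known for suitably factorable moduli [HB], and over function fields [SS].

For prime moduli I know of no bound, uniform in $c$, that saves a power at length $\sqrt p$, or that is nontrivial for arbitrary intervals of length $p^{1/2-\varepsilon}$. This remains so if exceptional primes are allowed.

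**Theorem 1.** *Fix $0<\varepsilon<1/4$ and integers $k,D\ge1$. There are $\eta>0$ and a set $\mathcal E$ of primes, with $\#(\mathcal E\cap[1,X])\ll X^{1-\varepsilon}$, with the following property. For every prime $p\notin\mathcal E$, every $c\not\equiv0\pmod p$, every real polynomial $\phi$ of degree at most $D$, and every interval $I$,*
$$
\sum_{n\in I,\ p\nmid n}e\Big(\frac{c\bar n^{k}}p+\phi(n)\Big)\ll_{\varepsilon,k,D}|I|\,p^{-\eta}+p^{\Theta/2+\varepsilon}.
$$

The threshold exponent $\Theta/2$ is $31/64$ using [CT], $7/16$ using [Li], and $1/4$ on GRH.

Put $\operatorname{Kl}(m;p)=p^{-1/2}\sum_{n=1}^{p-1}e((\bar n+mn)/p)$.

**Corollary 2.** *Take $k=D=1$ in Theorem 1. For $p\notin\mathcal E$, $p\nmid c$, and all intervals $I,I'$ of length at most $p$,*
$$
\#\{(n,m)\in I\times I':nm\equiv c \pmod p\}=\frac{|I||I'|}p+O\big((|I|p^{-\eta}+p^{\Theta/2+\varepsilon})\log p\big),
$$
$$
\sum_{m\in I}\operatorname{Kl}(cm;p)\ll p^{1/2-\eta}\log p+|I|\,p^{-\delta/2+\varepsilon}.
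$$

Take $\Theta=7/8$ and $\varepsilon$ small. The first estimate counts points of the modular hyperbola in arbitrarily placed boxes with sides $p^{7/16+2\varepsilon}$ and $p^{1-\eta/2}$, whereas Weil's bound needs area above $p^{3/2}$. The second gives cancellation among Kloosterman sums in every interval of length $p^{1/2-\eta/2}$.

### Character sums

Burgess [Bu] proved that a nonprincipal character modulo $p$ cancels in all intervals of length $p^{1/4+\varepsilon}$. For arbitrary intervals this exponent has not been improved, even on GRH. Define
$$
M^*(\chi)=\max_{|I|\le p}\ \max_{\alpha\in\mathbb R}\Big|\sum_{n\in I}\chi(n)e(n\alpha)\Big|.
$$
For nonprincipal $\chi$ the known bounds are
$$
\sqrt p\log\log p\ll M^*(\chi)\ll\sqrt p\log p. \tag{1}
$$
They are due to Montgomery [Mo] for the Legendre symbol, and to Iggidr [Ig] and Tardy [Ta] for other characters. Montgomery conjectured that the lower bound is the true order for the Fekete polynomial, that is, for the Legendre symbol and $I=[1,p]$. Iggidr supports this by distribution results that hold for most $\alpha$.

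**Theorem 3.** *For all but a proportion $O((\log P)^{-3/8})$ of the pairs $(p,\chi)$, with $p\sim P$ and $\chi$ a character modulo $p$, the following hold.*

*(i) For every interval $I$ of length $H\le p$,*
$$
\sum_{n\in I}\chi(n)\ll\frac{H}{\log(2+H/\log p)}.
$$

*(ii) For every interval $I$ with $|I|\le H\le p$, and every real $\alpha$,*
$$
\sum_{n\in I}\chi(n)e(n\alpha)\ll\frac H{\log 2H}+\sqrt H\log^2p.
$$

*(iii) $M^*(\chi)\ll\sqrt p\log\log p$.*

Part (iii) is sharp by (1). Part (i) gives cancellation whenever $H/\log p\to\infty$, and §5.4 shows that this condition is necessary. A weaker form of (iii) holds for every prime and does not need Theorem A.

**Theorem 4.** *For every prime $p$, all but $O(p/\log^2p)$ characters modulo $p$ satisfy $M^*(\chi)\ll\sqrt{p\log p}$.*

I do not remove the exceptional primes from Theorem 1, and its saving $\eta$ is small. Theorems 3 and 4 say nothing about a prescribed character, so Montgomery's conjecture for the Legendre symbol remains open.

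### Method

After averaging over $c$ or $\chi$, moments of short sums count roots modulo $p$ of integer polynomials that do not depend on $p$. On average over $p\sim Y$, the number of roots is close to the number of irreducible factors, whatever the size of $Y$. So information about small primes can be moved to large primes. This use of the prime ideal theorem comes from work of Breuillard and Varjú on random polynomials and random walks [BV1, BV2].

For Theorem 1 we use the shift $n\mapsto n+ab$ of Burgess and Karatsuba, as in [FI]. We then need our polynomials to be irreducible with a very small failure probability. We obtain this from the $q$-van der Corput method [GR, HB], applied modulo products of many small primes.

For Theorem 3 we avoid irreducibility altogether. We use a monotone sequence of test functions to descend through the scales $P,P^{1/2},P^{1/4},\dots$.

## 2. Roots of polynomials modulo primes

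We write $\mathbb E$ for an average and $\mathbb P$ for a probability. The average $\mathbb E_{p\sim Y}$ has weights proportional to $\log p$. All other averages are uniform.

For nonzero $F\in\mathbb Z[X]$, let $\rho_F(p)=\#\{x\in\mathbb F_p:F(x)=0\}$. Let $\kappa(F)$ be the number of distinct monic irreducible factors of $F$ over $\mathbb Q$.

**Lemma 5.** *Let $h,Y\ge2$. Suppose that $F\in\mathbb Z[X]$ has degree at most $h$, has coefficients of size at most $e^h$, and is not the zero polynomial modulo any $p\sim Y$. Then*
$$
\mathbb E_{p\sim Y}\,\rho_F(p)=\kappa(F)+O(h^3Y^{-\delta}\log^2Y).
$$

*Proof.* Let $K$ be a number field of degree $n_K$ and absolute discriminant $D_K$. By Theorem A and the functional equation, the nontrivial zeros of $\zeta_K$ have real parts in $[\delta,\Theta]$. The number with imaginary part in $[T,T+1]$ is $O(\log D_K+n_K\log(|T|+2))$. The explicit formula truncated at height $x$ (see [LO, Lemma 5.4 and Theorem 7.1]) therefore gives, uniformly in $K$ and $x\ge 2$,
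$$
\sum_{N\mathfrak p^m\le x}\log N\mathfrak p=x+O\big(x^\Theta(n_K+\log D_K)\log^2x\big). \tag{2}
$$

We may assume that $F$ is nonconstant. Let $F_0$ be the product of its distinct primitive irreducible factors $F_1,\dots,F_\kappa$ of positive degree. Let $\Delta$ be the absolute value of the product of the leading coefficient and the discriminant of $F_0$. The Mahler measure of $F_0$ is at most that of $F$, hence at most $(h+1)e^h$. Thus $\log\Delta\ll h^2$.

The discriminant of each field $K_i=\mathbb Q[X]/(F_i)$ divides $\Delta$. For $p\sim Y$ with $p\nmid\Delta$, Dedekind's factorization theorem shows that $\rho_F(p)$ is the total number of prime ideals of norm $p$ in the fields $K_i$.

With weight $\log p$, the primes dividing $\Delta$ contribute $O(h^3)$ to either count. Higher powers, and prime ideals of degree at least two, contribute $O(h\sqrt Y)$ in total to the sums (2) for the $K_i$ with $x\le 2Y$. Hence
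$$
\sum_{p\sim Y}\rho_F(p)\log p=\kappa(F)Y+O(h^3Y^\Theta\log^2Y).
$$
Now divide by $\sum_{p\sim Y}\log p$, which is $\gg Y$ and equals $Y+O(Y^\Theta\log^2Y)$. ∎

## 3. Kloosterman sums

Fix $k$. For $c\in\mathbb F_p^*$, put $u_{p,c}(n)=e(c\bar n^k/p)$ if $p\nmid n$, and $u_{p,c}(n)=0$ otherwise.

### 3.1 Products of small primes

The following is the standard $q$-van der Corput estimate. We include its short proof.

**Lemma 6.** *Fix $J\ge2$. Let $\ell_1,\dots,\ell_J$ be distinct primes in $(L,2^JL]$, and let $B\ge L^3$ be an integer. For all $c_j\in\mathbb F_{\ell_j}^*$ and $x_j\in\mathbb F_{\ell_j}$,*
$$
\mathbb E_{1\le b\le B}\prod_{j=1}^Ju_{\ell_j,c_j}(x_j+b)\ll_{J,k}L^{-2^{-J}}.
$$

*Proof.* We may assume $L>k$. Put $v_j(b)=u_{\ell_j,c_j}(x_j+b)$. For $\mathbf h=(h_2,\dots,h_J)\in\{1,\dots,\ell_1\}^{J-1}$, let $s(\mathbf h)=\sum_{j\ge2}\ell_jh_j$. Replacing $b$ by $b+s(\mathbf h)$ changes the average by $O(L^2/B)=O(1/L)$.

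Fix $b$. For $j\ge2$, the factor $v_j(b+s(\mathbf h))$ does not depend on $h_j$. We remove these factors by $J-1$ applications of Cauchy–Schwarz. Since each $\ell_jh_j$ is uniformly distributed modulo $\ell_1$, this gives
$$
\Big|\mathbb E_{\mathbf h}\prod_{j=1}^Jv_j(b+s(\mathbf h))\Big|^{2^{J-1}}
\le\mathbb E_{\mathbf t\in\mathbb F_{\ell_1}^{J-1}}\,\mathbb E_{y\in\mathbb F_{\ell_1}}\prod_{\omega\in\{0,1\}^{J-1}}\mathcal C^{|\omega|}v_1(y+\omega\cdot\mathbf t),
$$
where $\mathcal C$ denotes complex conjugation.

For all but a proportion $O(1/L)$ of the $\mathbf t$, the values $\omega\cdot\mathbf t$ are distinct. The sum over $y$ is then a complete exponential sum whose phase is a rational function of bounded degree, with poles of order $k<\ell_1$. By Weil's bound, the average over $y$ is $O(L^{-1/2})$. The lemma follows. ∎

### 3.2 A moment estimate

In the next proposition, bounding the number of roots of each polynomial by its degree would give $O(P)$. That bound leads exactly to the Pólya–Vinogradov range.

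**Proposition 7.** *Fix $0<\beta\le1/2$. There is an integer $r=r(\beta)$ such that, for large $P$, for $B=\lfloor P^\beta\rfloor$, and for any complex $w_1,\dots,w_B$ with $|w_b|\le1$,*
$$
\mathbb E_{p\sim P}\sum_{c\in\mathbb F_p^*}\sum_{x\in\mathbb F_p}\big|\mathbb E_{b\le B}\,w_bu_{p,c}(x+b)\big|^{2r}\ll_{\beta,k}P^\Theta\log^5P.
$$

*Proof.* Put $L=B^{1/3}$. Fix an even integer $J\ge8/(\beta\delta)$ and set $r=2^JJ$. For large $P$ we have $L\ge P^{\beta/4}$, so
$$
L^J\ge L^{J\delta/2}\ge P. \tag{3}
$$

*Step 1: reduction to counting roots.* Let $\mathbf b$ be uniform on $\{1,\dots,B\}^{2r}$. For any prime $p$, define
$$
a_{\mathbf b}(p)=\frac1p\sum_{c\in\mathbb F_p^*}\sum_{x\in\mathbb F_p}\prod_{i=1}^ru_{p,c}(x+b_i)\overline{u_{p,c}(x+b_{r+i})}.
$$
Trivially $|a_{\mathbf b}(p)|\le p$. Introduce the integer polynomials
$$
G=\prod_{i=1}^{2r}(X+b_i)^k,\qquad
F=G\cdot\sum_{i=1}^r\Big(\frac1{(X+b_i)^k}-\frac1{(X+b_{r+i})^k}\Big).
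$$
Summing over $c$ gives
$$
a_{\mathbf b}(p)=\#\{x:F(x)=0,\ G(x)\ne0\}-\frac1p\#\{x:G(x)\ne0\}.
$$
In particular $a_{\mathbf b}(p)$ is real, and it equals $\rho_{FG}(p)-\rho_G(p)-1+O(1/p)$.

*Step 2: degenerate tuples.* Call $\mathbf b$ *degenerate modulo $p$* if each entry is congruent modulo $p$ to another entry. If $\mathbf b$ is not degenerate, some $b_i$ is incongruent to all the others. Then
$$
F(-b_i)=\pm\prod_{j\ne i}(b_j-b_i)^k\not\equiv0\pmod p,
$$
so $FG$ is nonzero modulo $p$.

Let $\mathcal D$ be the set of tuples that are degenerate modulo some prime $\ell\in(L,2^JL]$. Degeneracy modulo $\ell$ forces at least $r$ entries to be congruent to earlier entries, which has probability $O(L^{-r})$. Hence
$$
\mathbb P(\mathcal D)\ll L^{1-r}\le L^{-2J}. \tag{4}
$$

A tuple outside $\mathcal D$ has an entry different from all the others, so it is also nondegenerate modulo every prime $p>B$. Apply Lemma 5 to $FG$ and to $G$, with $h\ll\log P$. For $\mathbf b\notin\mathcal D$ and $Y\in\{L,2L,\dots,2^{J-1}L,P\}$, we get
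$$
\mathbb E_{p\sim Y}\,a_{\mathbf b}(p)=m(\mathbf b)+O(Y^{-\delta}\log^5P). \tag{5}
$$
Here $m(\mathbf b)=\kappa(FG)-\kappa(G)-1$ is a bounded integer that does not depend on $Y$.

*Step 3: $m(\mathbf b)$ is almost always zero.* Define
$$
\Pi(\mathbf b)=\prod_{j=1}^J\mathbb E_{\ell_j\sim2^{j-1}L}\,a_{\mathbf b}(\ell_j).
$$
The primes $\ell_j$ lie in disjoint ranges. For each choice of them, Lemma 6 gives
$$
\mathbb E_{\mathbf b}\prod_{j=1}^Ja_{\mathbf b}(\ell_j)
=\frac1{\ell_1\cdots\ell_J}\sum_{(c_j),(x_j)}\Big|\mathbb E_{b\le B}\prod_{j=1}^Ju_{\ell_j,c_j}(x_j+b)\Big|^{2r}
\ll L^{J-2r/2^J}=L^{-J}.
$$
Thus $\mathbb E_{\mathbf b}\Pi(\mathbf b)\ll L^{-J}$. On the other hand, for large $P$:

- If $\mathbf b\notin\mathcal D$ and $m(\mathbf b)\ne0$, then $\Pi(\mathbf b)=(1+o(1))m(\mathbf b)^J\ge1/2$, by (5) and because $J$ is even.
- If $\mathbf b\notin\mathcal D$ and $m(\mathbf b)=0$, then $|\Pi(\mathbf b)|\le L^{-J\delta/2}$, by (5).
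- If $\mathbf b\in\mathcal D$, then $|\Pi(\mathbf b)|\ll L^J$.

Using (3) and (4), we conclude that
$$
\mathbb P\big(\mathbf b\notin\mathcal D,\ m(\mathbf b)\ne0\big)\ll L^{-J}+L^{-J\delta/2}+L^J\,\mathbb P(\mathcal D)\ll1/P. \tag{6}
$$

*Step 4: return to the large primes.* Expand the $2r$-th power. Since the weights do not depend on $p$,
$$
\mathbb E_{p\sim P}\frac1p\sum_{c\neq 0}\sum_x\big|\mathbb E_b\,w_bu_{p,c}(x+b)\big|^{2r}
\le\mathbb E_{\mathbf b}\big|\mathbb E_{p\sim P}\,a_{\mathbf b}(p)\big|.
$$
By (3)–(6), the right side is $\ll P^{-\delta}\log^5P+P^{-1}+P\,\mathbb P(\mathcal D)\ll P^{-\delta}\log^5P$. The terms on the left are nonnegative and $p\le2P$, so the proposition follows. ∎

### 3.3 Proof of Theorem 1

Put $E=D(D+1)$ and $\beta=\varepsilon/(2E+6)$. Let $P$ be a large power of two, and take $B$ and $r$ from Proposition 7.

Let $\mathcal N$ be the set of the $B^E$ polynomials
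$$
\nu(X)=B^{-D-1}\sum_{j=1}^Dn_jX^j,\qquad n_j\in\{0,\dots,B^{D+1}-1\}.
$$
For every real polynomial $\psi$ of degree at most $D$, some $\nu\in\mathcal N$ satisfies
$$
e(\psi(b))=e(\psi(0))\,e(\nu(b))+O(1/B)\qquad(b=1,\dots,B). \tag{7}
$$
Define
$$
W_p(c,x)=\max_{\nu\in\mathcal N}\big|\mathbb E_{b\le B}\,e(\nu(b))u_{p,c}(x+b)\big|.
$$
Sum Proposition 7 over $\nu$ and apply Markov's inequality. All but $O(P^{1-\varepsilon})$ primes $p\sim P$ then satisfy
$$
\sum_{c\ne0}\sum_xW_p(c,x)^{2r}\le B^{E+1}P^{\Theta+\varepsilon}. \tag{8}
$$
Let $\mathcal E$ consist of the primes that fail (8), as $P$ varies, together with the finitely many small primes not covered.

Suppose that $p$ satisfies (8). Let $S$ be the sum in Theorem 1, and assume first that $H=|I|$ satisfies $p^{\Theta/2+\varepsilon}\le H\le p$. Put $A=\lfloor H/B^2\rfloor$, so that $1\le A<p$.

For $1\le a\le A$ and $1\le b\le B$, replacing $n$ by $n+ab$ changes $S$ by $O(H/B)$. Moreover,
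$$
u_{p,c}(n+ab)=u_{p,c\bar a^k}(n\bar a+b).
$$
Average over $a$ and $b$, and apply (7) to $\psi(b)=\phi(n+ab)$. This gives
$$
\frac{|S|}H\le\mathbb E_{n\in I}\,\mathbb E_{a\le A}\,W_p(c\bar a^k,n\bar a)+O(1/B).
$$

The map $(n,a)\mapsto(c\bar a^k,n\bar a)\in\mathbb F_p^*\times\mathbb F_p$ is at most $k$-to-one. Indeed, its first coordinate leaves at most $k$ choices of $a$, and its second then determines $n$. By Hölder's inequality and (8),
$$
\frac{|S|}H\ll\Big(\frac{B^{E+1}P^{\Theta+\varepsilon}}{AH}\Big)^{1/2r}+\frac1B
\ll\big(B^{E+3}P^{-\varepsilon}\big)^{1/2r}+\frac1B\ll p^{-\eta},
$$
where $\eta=\min(\varepsilon/4r,\beta)$.

For shorter intervals use the trivial bound. Split longer intervals into blocks of length $p$ and one remainder. ∎

### 3.4 Proof of Corollary 2

The number of points to be counted is
$$
\frac1p\sum_{h\bmod p}\ \sum_{m\in I'}e(-hm/p)\sum_{n\in I,\ p\nmid n}e(hc\bar n/p).
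$$
The term $h=0$ is $|I||I'|/p+O(1)$. For the other terms, use Theorem 1 and $\sum_{h\ne0}|\sum_{m\in I'}e(-hm/p)|\ll p\log p$.

For the second assertion, write
$$
\sqrt p\sum_{m\in I}\operatorname{Kl}(cm;p)=\sum_{|n|<p/2}u_{p,c}(n)\sum_{m\in I}e(mn/p).
$$
Put $N=p/|I|$ and $H_0=p^{\Theta/2+\varepsilon}$. By Theorem 1, applied for each $m$, the terms with $|n|\le N$ contribute $O(p^{1-\eta}+|I|H_0)$.

For the other terms, the inner sum has the form $(e(n\alpha_1)-e(n\alpha_2))/(2i\sin(\pi n/p))$. By Theorem 1 and partial summation, a block $M<|n|\le2M$ contributes $O(p^{1-\eta}+pH_0/M)$. Now sum over $M=N,2N,4N,\dots$. ∎

## 4. Large values of short character sums

### 4.1 A positive functional

Fix an integer $B\ge2$, and let $\mathbb T$ be the unit circle. For a function $\Phi(z)=\sum_{a\in\mathbb Z^B}\widehat\Phi(a)z^a$ on $\mathbb T^B$, put
$$
\|\Phi\|=\sum_a|\widehat\Phi(a)|\,2^{|a|},\qquad|a|=\sum_b|a_b|.
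$$
This norm is submultiplicative. We consider only functions of finite norm.

Let $p>B$, let $\chi$ be a character modulo $p$, and let $x\in\mathbb F_p$. Define a probability measure $\mu_{\chi,x}$ on $\mathbb T^B$ as follows. If $x+b\ne0$, set $z_b=\chi(x+b)$. If $x+b=0$, which happens for at most one $b$, let $z_b$ be uniform on $\mathbb T$. Put
$$
V_p(\Phi)=\mathbb E_{\chi\bmod p}\sum_{x\in\mathbb F_p}\int\Phi\,d\mu_{\chi,x}.
$$
If $\Phi\le\Psi$ pointwise, then $V_p(\Phi)\le V_p(\Psi)$.

For $a\ne0$, define
$$
f_a=\prod_{a_b>0}(X+b)^{a_b},\qquad g_a=\prod_{a_b<0}(X+b)^{-a_b},\qquad F_a=f_a-g_a.
$$
Since $p>B$, the polynomials $f_a$ and $g_a$ are distinct and coprime modulo $p$. Also $\int z^a\,d\mu_{\chi,x}=\chi(f_a(x))\bar\chi(g_a(x))$. Orthogonality of characters gives the exact formula
$$
V_p(\Phi)=p\,\widehat\Phi(0)+\sum_{a\ne0}\widehat\Phi(a)\rho_{F_a}(p). \tag{9}
$$

The polynomial $F_a$ has degree at most $|a|$ and coefficients of size at most $2(B+1)^{|a|}$. So for $Y\ge B$, Lemma 5 applies with $h\ll|a|\log Y$, and its error term is $O(2^{|a|}Y^{-\delta/2})$. Therefore
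$$
\mathbb E_{p\sim Y}V_p(\Phi)=\sum_{a\ne0}\widehat\Phi(a)\kappa(F_a)+O\big(Y|\widehat\Phi(0)|+Y^{-\delta/2}\|\Phi\|\big). \tag{10}
$$
We will not evaluate the main term in (10). We use only that it is independent of $Y$.

### 4.2 Descent through the scales

**Proposition 8.** *There is a constant $C_1$ with the following property. Let $P$ be large, let $B$ be an integer with $2\log P\le B\le P$, and put $\lambda=B/\log P$. For any $w_1,\dots,w_B\in\mathbb T$,*
$$
\mathbb E_{p\sim P}\,\mathbb E_{\chi\bmod p}\,\#\Big\{x\in\mathbb F_p:\big|\mathbb E_{b\le B}\,w_b\chi(x+b)\big|\ge\frac{C_1}{\log\lambda}\Big\}\ll B^{1/8}\sqrt{\log P}.
$$

*Proof.* Put $T(z)=\operatorname{Re}\mathbb E_{b\le B}\,w_bz_b$, so that $\|T\|=2$. Let $t_0=(\delta/160)\log\lambda$, and fix $t\in[0,t_0]$.

Let $Y_j=P^{2^{-j}}$, and choose $J\ge0$ with $B\le Y_J<B^2$. For $0\le j\le J$, define
$$
n_j=\Big\lceil\frac{4\log Y_j}{\log\lambda}\Big\rceil\le\frac{5\log Y_j}{\log\lambda},\qquad
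\Phi_j=\sin^{2n_j}(tT).
$$
The inequality holds because $Y_j\ge B\ge\lambda$. These functions have three properties.

First, the $n_j$ are nonincreasing, so
$$
0\le\Phi_0\le\Phi_1\le\dots\le\Phi_J. \tag{11}
$$

Second, the power series of the sine gives $\|\sin(tT)\|\le e^{2t}$. Hence
$$
\|\Phi_j\|\le e^{4n_jt}\le Y_j^{\delta/8}. \tag{12}
$$

Third, for Haar measure we have $\int_{\mathbb T^B}|\mathbb E_b\,w_bz_b|^{2n}\le n!/B^n$. Also $t^2n_j/B\le(\log\lambda)/\lambda\le\lambda^{-1/2}$. Since $|\sin y|\le|y|$,
$$
0\le\widehat\Phi_j(0)\le(t^2n_j/B)^{n_j}\le\lambda^{-n_j/2}\le Y_j^{-2}. \tag{13}
$$

Put $U_j=\mathbb E_{p\sim Y_j}V_p(\Phi_j)$. For $j<J$, apply (10) to the single function $\Phi_j$ at the two scales $Y_j$ and $Y_{j+1}=\sqrt{Y_j}$. The main terms agree. By (12) and (13), both errors are $O(Y_j^{-\delta/8})$. With (11), this gives
$$
U_j=\mathbb E_{p\sim Y_{j+1}}V_p(\Phi_j)+O(Y_j^{-\delta/8})\le U_{j+1}+O(Y_j^{-\delta/8}).
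$$
These errors have sum $O(1)$, because $Y_{J-i}\ge B^{2^i}$.

At the last scale, use (9) and the trivial bound $\rho_{F_a}(p)\le|a|$. This gives
$$
U_J\le2Y_J\widehat\Phi_J(0)+\|\Phi_J\|\ll Y_J^{\delta/8}\le B^{1/8}.
$$
We have shown, uniformly for $0\le t\le t_0$, that
$$
\mathbb E_{p\sim P}V_p\big(\sin^{2n_0}(tT)\big)\ll B^{1/8}. \tag{14}
$$

Now average over $t$. If $|T(z)|\ge\pi/t_0$, then complete periods of $t\mapsto\sin^{2n_0}(tT(z))$ cover at least half of $[0,t_0]$. Hence
$$
\frac1{t_0}\int_0^{t_0}\sin^{2n_0}(tT(z))\,dt\ge\frac12\binom{2n_0}{n_0}4^{-n_0}\gg\frac1{\sqrt{\log P}}.
$$
The condition $|T|\ge\pi/t_0$ holds on the whole support of $\mu_{\chi,x}$ whenever
$$
\big|\operatorname{Re}\mathbb E_b\,w_b\chi(x+b)\big|\ge\pi/t_0+1/B.
$$
By (14), the mean number of such $x$ is $O(B^{1/8}\sqrt{\log P})$. Replacing $w_b$ by $iw_b$ treats the imaginary part. Since $1/B\le1/\log\lambda$, the proposition follows with $C_1=2(160\pi/\delta+1)$. ∎

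## 5. Proofs of Theorems 3 and 4

### 5.1 Two reductions

Shifting the interval gives, for every integer $B\ge1$,
$$
\Big|\sum_{n\in I}\chi(n)e(n\alpha)\Big|\le\sum_{x\in I}\big|\mathbb E_{b\le B}\,e(b\alpha)\chi(x+b)\big|+2B. \tag{15}
$$
When $|I|\le p$, the values of $x$ here are distinct modulo $p$.

Next define
$$
\sigma_\chi(H)=\frac1H\max_{|I|\le H}\max_\alpha\Big|\sum_{n\in I}\chi(n)e(n\alpha)\Big|.
$$
Note that $\sigma_{\bar\chi}=\sigma_\chi\le1$.

**Lemma 9.** *If $\chi$ is nonprincipal modulo $p$, then*
$$
M^*(\chi)\ll\sqrt p\,\Big(1+\sum_{1\le 2^j\le p}\sigma_\chi(2^j)\Big).
$$

*Proof.* Let $I=\{n_1+1,\dots,n_2\}$ have length at most $p$. Choose an integer $m$ with $|p\alpha+m|\le1/2$, and put $\xi_h=\alpha+(m+h)/p$. The Gauss sum $\tau(\bar\chi)$ has modulus $\sqrt p$, and
$$
\tau(\bar\chi)\sum_{n\in I}\chi(n)e(n\alpha)=\sum_{|h|<p/2}\bar\chi(m+h)\sum_{n\in I}e(n\xi_h).
$$
The term $h=0$ has size at most $p$. For $h\ne0$ we have $|h|/2p\le|\xi_h|\le1/2$, and the inner sum is
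$$
\frac{e((n_2+\frac12)\xi_h)-e((n_1+\frac12)\xi_h)}{2i\sin\pi\xi_h}.
$$
Both exponentials are linear phases in $h$. On each of the ranges $h>0$ and $h<0$, the factor $1/\sin\pi\xi_h$ is monotone and $O(p/|h|)$. By partial summation, the block $2^j\le|h|<2^{j+1}$ contributes $O(p\,\sigma_\chi(2^j))$. ∎

### 5.2 Proof of Theorem 3

We may assume that $P$ is large. For $j\ge1$ with $2^j\le\sqrt P$, put $B_j=\lceil2^j\log P\rceil$ and
$$
N_j(\chi,\alpha)=\#\Big\{x\in\mathbb F_p:\big|\mathbb E_{b\le B_j}e(b\alpha)\chi(x+b)\big|\ge\frac{C_1}{j\log2}\Big\}.
$$
For each fixed $\alpha$, Proposition 8 gives
$$
\mathbb E_{p\sim P}\,\mathbb E_\chi\,N_j(\chi,\alpha)\ll2^{j/8}(\log P)^{5/8}.
$$
Let $\mathcal A_j$ be the set of multiples of $1/(jB_j)$ in $[0,1)$. By Markov's inequality, the bounds
$$
N_j(\chi,0)\le2^j\log P,\qquad\sum_{\alpha\in\mathcal A_j}N_j(\chi,\alpha)\le4^j\log^2P \tag{16}
$$
hold for all $j$ at once, outside a set of pairs $(p,\chi)$ of measure
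$$
\ll(\log P)^{-3/8}\sum_{j\ge1}j\,2^{-7j/8}\ll(\log P)^{-3/8}.
$$
Our measure on pairs is comparable to the uniform one. We also discard the principal characters.

Assume (16), and let $|I|\le H\le p$. By (15),
$$
\sum_{n\in I}\chi(n)\ll H/j+2^j\log P.
$$
If $H\ge4\log P$, choosing $j$ with $4^j\le H/\log P<4^{j+1}$ proves (i). For smaller $H$, part (i) is trivial.

For (ii), replace $\alpha$ in the inner average of (15) by the nearest element of $\mathcal A_j$ modulo $1$. This changes the average by $O(1/j)$. Hence
$$
\sum_{n\in I}\chi(n)e(n\alpha)\ll H/j+4^j\log^2P.
$$
If $H\ge16$, choosing $j$ with $16^j\le H<16^{j+1}$ proves (ii). For smaller $H$, part (ii) is trivial.

Finally, (ii) and Lemma 9 give
$$
\frac{M^*(\chi)}{\sqrt p}\ll1+\sum_{1\le 2^j\le p}\min\Big(1,\ \frac1{j+1}+2^{-j/2}\log^2p\Big)\ll\log\log p.
$$
This is (iii). ∎

### 5.3 Proof of Theorem 4

Let $p$ be large, and let $B$ be a power of two with $\log^4p\le B\le p^{1/5}$. Put $r=\lceil2\log p/\log B\rceil$, so that $r\le\sqrt B$. Take $\Phi(z)=|\mathbb E_{b\le B}\,e(b\alpha)z_b|^{2r}$.

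We have $\widehat\Phi(0)\le(r/B)^r\le1/p$ and $\sum_a|\widehat\Phi(a)|\le1$. Every $F_a$ that occurs has degree at most $r$. So (9) gives $V_p(\Phi)\le r+1$. It follows that
$$
\mathbb E_\chi\,\#\big\{x:|\mathbb E_{b\le B}\,e(b\alpha)\chi(x+b)|\ge2B^{-1/2r}\big\}\le(r+1)B.
$$

Sum these counts over the $B^2$ multiples $\alpha$ of $B^{-2}$ in $[0,1)$. The total exceeds $B^4$ for only a proportion $O(B^{-1/2})$ of the characters. Summing over $B$, we discard $O(p/\log^2p)$ characters.

For each remaining character, (15) shows that for $|I|\le H\le p$ and all real $\alpha$,
$$
\sum_{n\in I}\chi(n)e(n\alpha)\ll HB^{-1/2r}+B^4.
$$
If $H\ge32\log^{20}p$, choose $B$ with $B^5\le H<32B^5$. We obtain
$$
\sigma_\chi(H)\ll\exp\big(-c_0\log^2H/\log p\big)
$$
for an absolute constant $c_0>0$. For smaller $H$ this bound is trivial. Its sum over $H=2^j$ is $O(\sqrt{\log p})$, so Lemma 9 completes the proof. ∎

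### 5.4 The range in Theorem 3(i) is optimal

Fix $\Lambda\ge1$, and put $H=\lceil\Lambda\log p\rceil$ and $s=1/(4\Lambda)$. Let $\chi$ be any nonreal character modulo $p$. Consider the nonnegative Riesz product
$$
R(x)=\prod_{b\le H}\big(1+s\operatorname{Re}\chi(x+b)\big).
$$
The coefficients in its expansion have sum $(1+s)^H\ll p^{1/4}$.

By Weil's bound, $\mathbb E_x\prod_{b\le H}\chi(x+b)^{a_b}\ll H/\sqrt p$ unless every $a_b$ is divisible by the order of $\chi$. Here negative powers mean powers of $\bar\chi$. Since the order is at least $3$,
$$
\mathbb E_xR(x)=1+O(Hp^{-1/4}),\qquad
\mathbb E_xR(x)\bar\chi(x+b)=\frac s2+O(Hp^{-1/4})\quad(1\le b\le H).
$$
Summing over $b$, we find an $x$ with
$$
\Big|\sum_{b\le H}\chi(x+b)\Big|\ge\Big(\frac1{8\Lambda}-o(1)\Big)H.
$$
So, for fixed $\Lambda$, no nonreal character has sum $o(H)$ on every interval of length $H=\lceil\Lambda\log p\rceil$.
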